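\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\Om}{\Omega}
\newcommand{\Os}{\Omega^*}
\newcommand{\bOs}{\overline{\Omega^*}}
\newcommand{\bX}{\overline X}
\newcommand{\F}{\mathcal F}
\newcommand{\fS}{\mathfrak S}
\newcommand{\II}{\mathrm{II}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Hn}{\mathcal H^{n-1}}

\begin{document}

\title[Free boundaries beyond the MTW condition]{Regularity of free boundaries in optimal transportation beyond the Ma--Trudinger--Wang condition}
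\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the free boundary in optimal partial transport is $C^{2,\alpha}$, and smooth for smooth data, for general costs. We assume that the target and the sublevel sets of the cost are uniformly $c$-convex. In the plane no curvature condition on the cost is needed. In higher dimensions it suffices that the negative part of the Ma--Trudinger--Wang tensor be at most a dimensional constant times the product of the curvatures of these sets, and a bound of this type is necessary. The condition does not involve the densities. The same argument shows that optimal maps between uniformly $c$-convex domains are then smooth near the boundary, although they may be discontinuous inside.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Om,\Os\subset\R^n$, $n\ge2$, be bounded domains carrying densities $f,g$, and let $c(x,y)$ be the cost of moving a unit of mass from $x$ to $y$. Fix
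\begin{equation}\label{mass}
0<m\le\min\Big\{\int_\Om f,\ \int_{\Os}g\Big\}.
\end{equation}
In the optimal partial transport problem one minimises $\int c\,d\gamma$ over the nonnegative measures $\gamma$ of mass $m$ whose marginals are dominated by $f$ and $g$. In the situations considered here, a minimiser exhausts the mass in an open set $U\subset\Om$, the active domain, and leaves the rest untouched. The \emph{free boundary} is $\F=\p U\cap\Om$.

For the quadratic cost, Caffarelli and McCann \cite{CM} proved that $\F$ is $C^{1,\alpha}$ when the domains are strictly convex and separated. Overlapping domains were treated by Figalli \cite{Fi} and Indrei \cite{I}. Chen and Liu \cite{CL} obtained $C^{2,\alpha}$ regularity for convex domains that are far apart, and Chen, Liu and Wang \cite{CLW} obtained it for disjoint uniformly convex domains at any distance. For other costs, Chen and Indrei \cite{CI} proved $C^{1,\alpha}$ regularity under the strong Ma--Trudinger--Wang (MTW) condition. Higher regularity for non-quadratic costs, in particular for $|x-y|^p/p$, was raised in \cite[Remark 1.2]{CL}. To our knowledge it has remained open for every such cost.

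For the complete transport problem, the MTW condition gives smoothness of optimal maps \cite{MTW,TW}, and its weak form is necessary even for their continuity \cite{Lo}. Recently Hong and Wang \cite{HW} extended the boundary theory of Collins and Tong \cite{CT} to the strong MTW condition. When the weak condition fails, one has regularity outside a closed null set \cite{DF}, and perturbation theorems whose smallness assumptions depend on the densities \cite{CGN,CF,CF2}. It is natural to expect that the same condition governs the free boundary. We show that a weaker condition is enough, and that in the plane none is needed.

\smallskip
Let $X\supset\Om$ be a bounded domain, let $c$ be smooth near $\bX\times\bOs$, and put $b=-c$,
\[
P_x(y)=b_x(x,y),\qquad Q_y(x)=b_y(x,y).
\]
A curve $x_s$ is a \emph{$c$-segment} with respect to $y$ if $Q_y(x_s)$ is affine in $s$. Likewise $y_t$ is a $c$-segment with respect to $x$ if $P_x(y_t)$ is affine in $t$. We make the following assumptions.

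\begin{itemize}
\item[(H1)] For all $x\in\bX$ and $y\in\bOs$, the maps $P_x$ and $Q_y$ are diffeomorphisms of $\bOs$ and $\bX$ onto convex sets.

\item[(H2)] $\p\Os\in C^{2,\alpha}$, where $0<\alpha<1$. Let $\rho^*$ be the signed distance to $\p\Os$, positive inside, and let $\nu^*=D\rho^*$. There is $\kappa^*>0$ such that
\[
\II^*(\eta,\eta):=-\tfrac{d^2}{dt^2}\rho^*(y_t)\big|_{t=0}\ge\kappa^*|\eta|^2
\]
for every $c$-segment $y_t$, with respect to any $x\in\bX$, which is tangent to $\p\Os$ at $t=0$ with velocity $\eta$.

\item[(H3)] $b_y\cdot b_{xy}^{-1}b_x<0$. Let $\nu(x,y)$ be the unit vector in the direction of $b_{xy}^{-1}b_x$. There is $\kappa>0$ such that
\begin{equation}\label{sub}
\big(Q_y(x)-Q_y(x_0)\big)\cdot\nu(x_0,y)\ge\frac\kappa2\,|Q_y(x)-Q_y(x_0)|^2\quad\text{if }c(x,y)\le c(x_0,y).
\end{equation}
The same holds, with some positive constant, when the two variables are exchanged.
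\end{itemize}

Conditions (H1) and (H2) are the usual twist and $c$-convexity assumptions. In the coordinates $Q_y$, the vector $\nu$ is the inner normal of a sublevel set of $c(\cdot,y)$, and \eqref{sub} says that this set has curvature at least $\kappa$. Condition (H3) is automatic for radial costs $c=\ell(|x-y|)$ with $\ell'\neq0$ and $\ell''>0$ on disjoint closed domains, since the sublevel sets are then balls. For the same reason it holds for the squared Riemannian distance away from the diagonal and the cut locus.

If $x_s$ and $y_t$ are $c$-segments through $x$ and $y$, with respect to $y$ and $x$, with velocities $\xi$ and $\eta$, the MTW tensor is $\fS_{x,y}(\xi,\eta)=\p_s^2\p_t^2\,b(x_s,y_t)|_{s=t=0}$. Let $K\ge0$ be the smallest constant such that
\[
\fS_{x,y}(\xi,\eta)\ge-K\,|b_{xy}^T\xi|^2|\eta|^2\qquad\text{whenever }\xi\cdot b_{xy}\eta=0 .
\]
The weak MTW condition is the case $K=0$.

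\begin{theorem}\label{thm1}
Assume \textup{(H1)--(H3)}. Let $\Om\subset X$ be any open set, let $f\in C^\alpha(\Om)\cap L^1(\Om)$ and $g\in C^\alpha(\bOs)$ be positive, and let $m$ satisfy \eqref{mass}. There is $\eps_n\in(0,1)$, depending only on $n$, with the following properties.

\noindent $i)$ If $n=2$ or $K<\kappa\kappa^*$, the free boundary $\F$ is $C^1$.

\noindent $ii)$ If $n=2$ or $K\le\eps_n\kappa\kappa^*$, then $\F$ is $C^{2,\alpha}$. Near each point of $\F$, the optimal map is a $C^{1,\alpha}$ diffeomorphism up to $\F$.

\noindent $iii)$ If in addition $\p\Os,f,g$ are smooth, then $\F$ is $C^\infty$.
\end{theorem}

Thus the free boundary is smooth for all weak MTW costs satisfying (H1)--(H3), and for all planar costs satisfying (H1)--(H3). For power costs we obtain the following answer to the question in \cite{CL}, for uniformly convex targets. The required distance does not depend on the densities or on the mass.

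\begin{corollary}\label{cor1}
Let $c=|x-y|^p/p$ with $p>1$. Suppose that $\Om$ lies in a ball of radius $R$, and that $\Os$ is a convex $C^{2,\alpha}$ domain with principal curvatures at least $1/R$. If $\dist(\Om,\Os)\ge C(n,p)R$, the conclusions of Theorem \ref{thm1} $ii)$, $iii)$ hold for all $f,g,m$ as in that theorem.
\end{corollary}

The proof also applies to fixed boundaries.

\begin{theorem}\label{thm2}
Let $\Om=X$ and assume \textup{(H1)} and \textup{(H2)}. Suppose that $\p\Om\in C^{2,\alpha}$ and that every $Q_y(\Om)$ has principal curvatures at least $\kappa>0$. Let $f\in C^\alpha(\overline\Om)$ and $g\in C^\alpha(\bOs)$ be positive with equal mass. If $n=2$ or $K\le\eps_n\kappa\kappa^*$, the optimal map from $f$ to $g$ is a $C^{1,\alpha}$ diffeomorphism from a neighbourhood of $\p\Om$ in $\overline\Om$ onto a neighbourhood of $\p\Os$ in $\bOs$. It is smooth there if the data are smooth.
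\end{theorem}

When $K>0$, Loeper's theorem \cite{Lo} provides smooth positive densities with a discontinuous optimal map. So Theorem \ref{thm2} cannot be derived from a global regularity theorem. It says that the singularities stay away from the boundary.

Finally, for $n\ge3$ the curvature condition cannot be dropped. For $y\in\p\Os$ put $\beta=\nu(x,y)\cdot\nu^*(y)$. For a $c$-segment $x_s$ with velocity $\xi\perp b_x$, put $\II(\xi,\xi)=-\p_s^2b(x_s,y)/|b_{xy}^{-1}b_x|$. This is the second fundamental form of the sublevel set.

\begin{theorem}\label{thm3}
Assume \textup{(H1)--(H3)} and let $\Om=X$. Suppose that at some $(x_0,y_0)\in X\times\p\Os$ with $\beta>0$ there are vectors $\xi\perp b_x$ and $\eta\perp\nu^*$ such that $\xi\cdot b_{xy}\eta=0$ and
\begin{equation}\label{neg}
\beta\,\fS(\xi,\eta)+\II(\xi,\xi)\,\II^*(\eta,\eta)<0 .
\end{equation}
Then there are smooth positive $f,g$ and a mass $m$ for which $\F$ is not $C^1$.
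\end{theorem}

\begin{remark}
The mechanism is as follows. On the hypersurfaces $x_n=\kappa|x'|^2/2$ and $y_n=\kappa^*|y'|^2/2$, the product $x\cdot y$ contains the term $\kappa\kappa^*|x'|^2|y'|^2/4$. It has the form of an MTW term, with the good sign. The same effect appears in the example of costs on graphs of convex functions in \cite{MTW}. We use it to absorb the negative part of $\fS$, first in a maximum principle and then in a monotonicity formula. The first step builds on the proof of Loeper's principle by Kim and McCann \cite{KM}. The second builds on the formula of Collins and Tong \cite{CT}; see \cite{HW} for a version under the strong MTW condition.
\end{remark}

\begin{remark}
For $n\geq3$ and $\eps_n\kappa\kappa^*<K<\kappa\kappa^*$ we prove only $C^1$ regularity, and we do not know whether smoothness holds in this range. No assertion is made at points where $\overline\F$ meets $\p\Om$.
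\end{remark}

In \S\ref{S2} we fix notation. Part $i)$ of Theorem \ref{thm1} is proved in \S\ref{S3}. Parts $ii)$ and $iii)$ and Corollary \ref{cor1} are proved in \S\ref{S4}. Theorems \ref{thm2} and \ref{thm3} are proved in \S\ref{S5} and \S\ref{S6}.

\section{Preliminaries and notations}\label{S2}

\subsection{Potentials}
We use the duality theory of \cite[\S2]{CM}. There is a constant $\lambda$ such that, writing from now on $b=\lambda-c$, an optimal plan $\gamma$ is supported in the contact set
\[
\Gamma=\{(x,y)\in\bX\times\bOs:\ u(x)+v(y)=b(x,y)\},
\]
where
\[
u=\max\{u_1,0\},\qquad u_1(x)=\max_{y\in\bOs}\{b(x,y)-v(y)\},\qquad v(y)=\max\Big\{0,\ \max_{x\in\bX}\{b(x,y)-u(x)\}\Big\}.
\]
Moreover $u$ vanishes on the unused part of $f$, and $v$ vanishes on the unused part of $g$. The formula for $u$ serves to extend it from $\overline\Om$ to $\bX$.

These functions are Lipschitz and semiconvex. By (H3), the convex set $P_x(\bOs)$ does not contain the origin. Hence $u_1$ is locally strictly monotone in some direction, and $\{u_1=0\}$ is locally a Lipschitz hypersurface. The same applies to the inner maximum defining $v$. Therefore the marginals of $\gamma$ are $f\mathbf 1_U$ and $g\mathbf 1_V$, where
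\[
U=\Om\cap\{u>0\},\qquad V=\Os\cap\{v>0\},\qquad\text{and}\qquad\F=\Om\cap\{u_1=0\}.
\]
The plan is induced by an almost everywhere invertible map $T$, with $Du(x)=b_x(x,Tx)$.

We also use two classical facts about the Monge--Amp\`ere equation.
\begin{itemize}
\item[(A)] The Brenier potential between uniform measures of the same density, with convex target, is an Alexandrov solution of $\det D^2w=1$ in the interior of the source \cite{C92}.
\item[(B)] An Alexandrov solution of $\det D^2w=1$ in a bounded convex domain, with constant boundary values, is smooth in the interior. It satisfies interior estimates of all orders that depend only on the shape of the domain. See \cite{Fib}.
\end{itemize}

\subsection{Supporting functions}
Fix $x_0\in\bX$ and write $P=P_{x_0}$ and
\[
\phi_y(x)=b(x,y)-b(x_0,y).
\]
Let $y_t$ be a $C^2$ curve passing through $y$ with velocity $\eta$, and let $p(t)=P(y_t)$. Let $x_s$, $0\le s\le1$, be the $c$-segment from $x_0$ to $x$ with respect to $y$, and let $\Delta=Q_y(x)-Q_y(x_0)$. Then
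\begin{equation}\label{KM}
\frac d{dt}\phi_{y_t}(x)=\Delta\cdot\eta,\qquad
\frac{d^2}{dt^2}\phi_{y_t}(x)=\int_0^1(1-s)\,\fS_{x_s,y}(\dot x_s,\eta)\,ds+\Delta\cdot b_{xy}^{-1}(x_0,y)\,\ddot p .
\end{equation}
Indeed, if $\ddot p=0$, the function $s\mapsto\p_t^2\phi_{y_t}(x_s)$ vanishes to second order at $s=0$, and its second derivative is $\fS$; compare \cite{KM}. The last term accounts for the difference between the acceleration of $y_t$ and that of the tangent $c$-segment. Note that $b_{xy}^T\dot x_s=\Delta$.

\begin{lemma}\label{slide}
$a)$ Suppose that $y,y'\in\bOs$ and $P(y')=\mu P(y)$ with $\mu>1$. Then $b(x_0,y')<b(x_0,y)$. If $\phi_y(x)\ge0$, then $\phi_{y'}(x)\ge\phi_y(x)+C^{-1}(\mu-1)|x-x_0|^2$.

\noindent $b)$ Suppose that $y_0\in\p\Os$ and $Q_{y_0}(x)-Q_{y_0}(x_0)=s\nu^*(y_0)$ with $s>0$. Then $\phi_y(x)\ge\phi_{y_0}(x)+C^{-1}s|y-y_0|^2$ for all $y\in\bOs$.
\end{lemma}

\begin{proof}
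$a)$ The $c$-segment from $y$ to $y'$ has velocity in the direction of $b_{xy}^{-1}b_x$. Along it, $b(x_0,\cdot)$ decreases by (H3). As long as $\phi\geq0$, the derivative of $\phi$ is at least $C^{-1}|x-x_0|^2$, by \eqref{KM} and \eqref{sub}.

$b)$ Along the $c$-segment $x_s$ with respect to $y_0$, the derivative of $b(x_s,y)-b(x_s,y_0)$ is $\dot x_s\cdot(P_{x_s}(y)-P_{x_s}(y_0))$. The vector $\dot x_s$ is an inner normal of the uniformly convex set $P_{x_s}(\Os)$ at $P_{x_s}(y_0)$.
\end{proof}

\subsection{Normal coordinates}\label{normal}
Let $(x_0,y_0)\in\Gamma$ with $x_0\in\F$. We take $Q_{y_0}(x)-Q_{y_0}(x_0)$ and $b_{xy}^{-1}(x_0,y_0)(P(y)-P(y_0))$ as new coordinates, still called $x$ and $y$. Put
\[
\tilde b=\phi_y(x)-\phi_{y_0}(x),\qquad\tilde u=u_1-\phi_{y_0},\qquad\tilde v=v-b(x_0,\cdot).
\]
Then $\tilde u,\tilde v\ge0$, both vanish at the origin, and $\tilde u=\max_y(\tilde b-\tilde v)$. Moreover
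\begin{equation}\label{nf}
\tilde b(x,y)=x\cdot y+E(x,y),\qquad E(x,y)=R(x,y)+O\big(|x|^2|y|^2(|x|+|y|)\big).
\end{equation}
Here $R=\frac14\fS_{x_0,y_0}$ is quadratic in each variable. The function $E$ vanishes to second order on $\{x=0\}$ and on $\{y=0\}$, so the expansion may be differentiated. The vectors $\nu=\nu(x_0,y_0)$ and, if $y_0\in\p\Os$, $\nu^*=\nu^*(y_0)$ are the unit inner normals of $\{\phi_{y_0}>0\}$ and $\Os$ at the origin.

\section{$C^1$ regularity}\label{S3}

Throughout this section $x_0\in\F$ and $(x_0,y_0)\in\Gamma$. We use twice the following volume comparison, which is in the spirit of \cite{Lo}. The $\varrho$-neighbourhood of a fixed arc has volume of order $\varrho^{n-1}$. So, for small $\varrho$, its mass cannot be transported from or into a ball of radius $C\varrho$.

\begin{lemma}\label{bdry}
The segment from $0$ to $P(y_0)$ does not meet the open set $P(\Os)$. In particular, $y_0\in\p\Os$ and $\beta=\nu\cdot\nu^*\ge0$.
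\end{lemma}

\begin{proof}
Otherwise there are $0<\mu_1<\mu_2<\mu_3<1$ such that $y_\mu=P^{-1}(\mu P(y_0))\in\Os$ for $\mu\in[\mu_1,\mu_3]$. Since $u\ge\max\{\phi_{y_0},0\}$, Lemma \ref{slide} $a)$ gives $u\ge\phi_{y_\mu}$. It also gives $v(y_\mu)\ge b(x_0,y_\mu)>b(x_0,y_0)\ge0$, so $y_\mu\in V$.

Let $y$ be within distance $\varrho$ of $y_\mu$ for some $\mu\in[\mu_1,\mu_2]$, and let $(x,y)\in\Gamma$. Then $\phi_y(x)\ge u(x)\ge0$. The point $y'$ with $P(y')=(\mu_3/\mu)P(y)$ is within $C\varrho$ of $y_{\mu_3}$. Hence
\[
\phi_y(x)+C^{-1}|x-x_0|^2\le\phi_{y'}(x)\le\phi_{y_{\mu_3}}(x)+C\varrho|x-x_0|\le\phi_y(x)+C\varrho|x-x_0| .
\]
Thus $|x-x_0|\le C\varrho$, which contradicts the volume comparison.
\end{proof}

For the rest of the section we assume that $n=2$ or $K<\kappa\kappa^*$.

\begin{lemma}\label{uniq}
The point $y_0$ is the only point with $(x_0,y_0)\in\Gamma$.
\end{lemma}

\begin{proof}
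Let $y_1\ne y_0$ be another one, and put $p_i=P(y_i)$. By Lemma \ref{bdry} and strict convexity, $p_0$ and $p_1$ are linearly independent. Let
\[
\Om'=\{y\in\Os:\rho^*(y)>\delta|y-y_0|^2|y-y_1|^2\}.
\]
For small $\delta>0$ this domain satisfies (H1) and (H2), with a constant as close to $\kappa^*$ as we wish. Moreover $\p\Om'\cap\p\Os=\{y_0,y_1\}$. In this proof $\kappa^*,\nu^*,\II^*,\beta$ refer to $\Om'$.

For $t\in[0,1]$, let $p(t)=P(y_t)$ be the first point at which the ray from the origin through $(1-t)p_0+tp_1$ meets $P(\overline{\Om'})$. Then $y_t$ is a continuous curve from $y_0$ to $y_1$. For $0<t<1$ the ray is transversal to the boundary, so the curve is $C^2$ and $\beta=\nu(x_0,y_t)\cdot\nu^*(y_t)\in(0,1]$.

Since the curve $p(t)$ lies in a plane through the origin, $b_{xy}^{-1}\ddot p=a\nu+a'\eta$, where $\eta=\dot y_t$. Differentiating the equation of $\p\Om'$ twice gives $a\beta=\II^*(\eta,\eta)$. So at a critical point of $t\mapsto\phi_{y_t}(x)$, formula \eqref{KM} becomes
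\begin{equation}\label{crit}
\Delta\cdot\eta=0,\qquad\frac{d^2}{dt^2}\phi_{y_t}(x)=\int_0^1(1-s)\,\fS_{x_s,y_t}(\dot x_s,\eta)\,ds+\frac{\II^*(\eta,\eta)}{\beta}\,\Delta\cdot\nu .
\end{equation}

We claim that $\phi_{y_t}\le\max\{\phi_{y_0},\phi_{y_1},0\}$ on $\bX$. If this fails at some $x$, consider an interior maximum point $t$. There $\phi_{y_t}(x)>0$, so $\Delta\cdot\nu\ge\frac\kappa2|\Delta|^2>0$ by \eqref{sub}. If $K<\kappa\kappa^*$, the second derivative in \eqref{crit} is at least $\frac12(\kappa\kappa^*-K)|\Delta|^2|\eta|^2>0$, a contradiction. If $n=2$, then $\Delta\cdot\eta=0$ forces $\Delta=s\nu^*$, and $s>0$ because $\Delta\cdot\nu>0$. Lemma \ref{slide} $b)$ for $\Om'$ then gives $\phi_{y_0}(x)\ge\phi_{y_t}(x)$, again a contradiction.

Hence $u\ge\phi_{y_{1/2}}$. By (H3), the function $b(x_0,P^{-1}(\cdot))$ is quasiconcave, and it increases towards the origin along rays. Since $b(x_0,y_i)=v(y_i)\ge0$ for $i=0,1$, we get $b(x_0,y_{1/2})\ge0$. It follows that $v(y_{1/2})=b(x_0,y_{1/2})$, that is, $(x_0,y_{1/2})\in\Gamma$. But $y_{1/2}\in\Os$, contrary to Lemma \ref{bdry}.
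\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1} $i)$]
By Lemma \ref{uniq}, the semiconvex function $u_1$ has a single, nonzero, subgradient at every point of $\F$. Its subdifferential is upper semicontinuous. Therefore its zero set $\F$ is a $C^1$ hypersurface.
\end{proof}

For higher regularity we also need localisation in the other variable.

\begin{lemma}\label{inv}
We have $v(y_0)>0$, and $x_0$ is the only point with $(x_0,y_0)\in\Gamma$.
\end{lemma}

\begin{proof}
We work in normal coordinates. There $y\cdot\nu^*\ge(\kappa^*/2-o(1))|y|^2$ for $y\in\bOs$ near $0$.

\emph{Claim.} There is no vector $z$ with $z\cdot\nu>0$ such that $\tilde v(y)\ge z\cdot y$ for all $y\in\bOs$ near $0$.

Suppose that $z$ is such a vector. Fix $\delta>0$ with $(z-\delta\nu^*)\cdot\nu>0$. For small $t_0$, the segment $\{t(z-\delta\nu^*):t_0\le t\le2t_0\}$ lies in $U$. Let $x$ be within $\varrho\ll t_0$ of a point of this segment, and let $(x,y)\in\Gamma$. By Lemma \ref{uniq}, $y$ is close to $0$. Since $\tilde v\ge0$, we have $\tilde v(y)\ge tz\cdot y$, and so
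\[
0\le\tilde u(x)=x\cdot y+E(x,y)-\tilde v(y)\le-t\delta\,y\cdot\nu^*+\varrho|y|+Ct^2|y|^2 .
\]
For fixed small $t_0$ this gives $|y|\le C\varrho$. This contradicts the volume comparison and proves the claim.

Suppose that $v(y_0)=0$. Then $\tilde v\ge\max\{0,-a\}$, where $a=b(x_0,\cdot)$ and $a(0)=0$. By (H3), $N=Da(0)$ satisfies $N\cdot\nu<0$, and $D^2a(0)$ is negative definite on $N^\perp$. Hence $\max\{0,-a(y)\}\ge-\frac12N\cdot y$ near $0$, contrary to the claim.

Next suppose that $(x_1,y_0)\in\Gamma$ with $x_1\ne0$. Then $\phi_{y_0}(x_1)=u(x_1)\ge0$, so $x_1\cdot\nu\ge\frac\kappa2|x_1|^2$. Also $\tilde v(y)\ge x_1\cdot y+E(x_1,y)$.

If $n=2$ and $x_1=s\nu^*$, then $s>0$ and $\beta>0$. By Lemma \ref{slide} $b)$ we have $\tilde v(y)\ge C^{-1}|y|^2$. We also have $\tilde v(y)\ge s\,y\cdot\nu^*-C|y|^2$. A convex combination of the two gives $\tilde v(y)\ge C^{-1}y\cdot\nu^*$, contrary to the claim.

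In all other cases there is $0<M<\frac\kappa2|x_1|^2$ such that
\begin{equation}\label{Ex1}
E(x_1,y)\ge-M\,y\cdot\nu^*-C(x_1\cdot y)^2\qquad\text{for $y\in\bOs$ near $0$}.
\end{equation}
If $K<\kappa\kappa^*$, this holds because \eqref{KM} gives $E_{yy}(x_1,0)(\eta,\eta)\ge-\frac K2|x_1|^2|\eta|^2$ for $\eta\perp x_1$. If $n=2$ and $x_1$ is not parallel to $\nu^*$, it holds because $|y|^2\le C(x_1\cdot y)^2+C(y\cdot\nu^*)^2$.

Increase $M$ slightly and put $\ell(y)=(x_1-M\nu^*)\cdot y$. Then \eqref{Ex1} gives $\tilde v\ge\max\{0,\ell-C\ell^2\}\ge\ell/2$ near $0$. Since $(x_1-M\nu^*)\cdot\nu>0$, this contradicts the claim.
\end{proof}

\section{Higher order regularities}\label{S4}

We now work near $(x_0,y_0)$ in normal coordinates and drop the tildes. The change $x\to\kappa x/2$, $y\to\kappa^*y/2$, with $b,u,v$ multiplied by $\kappa\kappa^*/4$, preserves the form of \eqref{nf}. It turns both curvature bounds into $2$ and replaces $R$ by $4R/(\kappa\kappa^*)$. By \S\ref{S3}, we are in the following situation near the origin, with $\eps=\eps_n$.

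\begin{itemize}
\item[(L1)] $b$ has the form \eqref{nf}, and $u(x)=\max_{\overline V}\{b(x,\cdot)-v\}$, $v(y)=\max_{\overline U}\{b(\cdot,y)-u\}$. We use these formulas to define $u$ and $v$ in a full ball. Both vanish at $0$, while $u>0$ on $\overline U\setminus\{0\}$ and $v>0$ on $\overline V\setminus\{0\}$.

\item[(L2)] $U=\{\rho+\sigma u>0\}$ and $V=\{\rho^*+\sigma^*v>0\}$, with constants $\sigma\ge0$ and $\sigma^*=0$. The functions $\rho,\rho^*\in C^2$ vanish at $0$ and have unit gradients $\nu,\nu^*$ there, with $\beta=\nu\cdot\nu^*\ge0$. Moreover $D^2\rho(0)\le-2$ on $\nu^\perp$, and $D^2\rho^*(0)\le-2$ on $(\nu^*)^\perp$.

\item[(L3)] $\beta R(\xi,\eta)\ge-\eps|\xi|^2|\eta|^2$ whenever $\xi\cdot\nu=\eta\cdot\nu^*=\xi\cdot\eta=0$.

\item[(L4)] The plan $\gamma$ is supported in $\Gamma=\{(x,y)\in\overline U\times\overline V:u+v=b\}$. Its marginals are $f\mathbf 1_U$ and $g\mathbf 1_V$, with $f,g\in C^\alpha$ positive. If $(x,y)\in\Gamma$ and $x\in\p U$, then $y\in\p V$.
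\end{itemize}

In (L2), $\rho$ is a positive multiple of $\phi_{y_0}$. We keep $\sigma^*$ in the formulas so that each argument can be repeated with $x$ and $y$ exchanged. For $n=2$, condition (L3) always holds. It is trivial if $\beta=0$, and if $\beta>0$ there are no nonzero vectors $\xi,\eta$ to test.

\begin{proposition}\label{local}
There is $\eps_n>0$, depending only on $n$, such that \textup{(L1)--(L4)} with $\eps=\eps_n$ imply the following. We have $\beta>0$. Near $0$ the function $u$ is $C^{2,\alpha'}$ in $\overline U$ for some $\alpha'>0$, and $D^2u-b_{xx}(x,Tx)>0$.
\end{proposition}

In \S\ref{s41} we make the potentials convex by a change of variables and estimate their sections. In \S\ref{s42} a monotonicity formula selects scales at which the curvatures of the boundaries and of the cost become negligible. In \S\ref{s43} we blow up at these scales, and in \S\ref{s44} we iterate.

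All statements concern a sufficiently small neighbourhood of the origin, or sufficiently small heights $h$. We write $A\lesssim B$ if $A\le C(n)B$ there. Constants $C$ may depend on all the data. The distinction matters, because $\eps_n$ must depend only on $n$.

By (L1), the maximisers for $u(x)$ tend to $0$ as $x\to0$, and likewise for $v$. So $u(x)=o(|x|)$ and $v(y)=o(|y|)$. Put $D=\{\rho>0\}\subset U$ and $D^*=\{\rho^*>0\}\subset V$. Both sets are convex near $0$.

\subsection{Convexification and sections}\label{s41}

By (L3) and compactness, there are $K_0>0$ with $\beta K_0\le2\eps$ and $C_0\ge1$ such that, for all $\xi,\eta\in\R^n$,
\begin{equation}\label{Rlow}
R(\xi,\eta)\ge-K_0|\xi|^2|\eta|^2-C_0\big[(\xi\cdot\eta)^2+(\xi\cdot\nu)^2|\eta|^2+|\xi|^2(\eta\cdot\nu^*)^2\big].
\end{equation}
Put $d^*(y)=y\cdot\nu^*+\sigma^*v(y)$. By (L2) and $v=o(|y|)$,
\begin{equation}\label{depth}
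d^*(y)\ge\tfrac12|y|^2,\qquad(y\cdot\nu^*)^2=o(d^*(y))\qquad\text{for }y\in\overline V .
\end{equation}
To see the first inequality, use the expansion of $\rho^*$ when $|y\cdot\nu^*|\le\delta|y|$ for a small $\delta$. Otherwise $y\cdot\nu^*>\delta|y|$, and the inequality is clear. The second statement follows from the first. Define
\[
q(x)=4K_0|x|^2+4C_0(x\cdot\nu)^2,\qquad z=x+q(x)\nu^*,\qquad\Phi(x)=\frac z{1-\sigma^*z\cdot\nu^*}.
\]
Then $\Phi(x)=x+O(|x|^2)$ is a local diffeomorphism.

\begin{lemma}\label{convex}
Let $\eps\le1/32$. There are functions $\hat\rho\in C^2$ and $\hat u$ near $0$ with the following properties.

\noindent $a)$ $\hat\rho=(1+o(1))\,\rho\circ\Phi$, $D\hat\rho(0)=\nu$ and $D^2\hat\rho\le-I$.

\noindent $b)$ $\hat u=(1+o(1))\,u\circ\Phi$ is convex, and nondecreasing in the direction $\nu^*$.

\noindent $c)$ If $(\Phi(x),y)\in\Gamma$, then $\hat u$ has a subgradient $p$ at $x$ such that
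\begin{gather}
(1+o(1))\,p=y+\sigma^*v(y)\nu^*+O(|x|\,d^*(y)),\label{subg}\\
v(y)\le2\,x\cdot p,\qquad R(\Phi(x),y)\le x\cdot p+o(|x|^2|y|^2).\label{subg2}
\end{gather}
The factor $1+o(1)$ is a scalar. In particular $p\cdot\nu^*=(1+o(1))d^*(y)$.
\end{lemma}

\begin{proof}
On $\nu^\perp$, the Hessian of $\rho\circ\Phi$ at $0$ is at most $-2+8\beta K_0\le-3/2$. So $\hat\rho=\rho\circ\Phi-C(\rho\circ\Phi)^2$ satisfies $a)$ for large $C$.

For $y\in\overline V$ let
\begin{align*}
L_y(x)&=(1-\sigma^*z\cdot\nu^*)\big(b(\Phi(x),y)-v(y)\big)\\
&=x\cdot\big(y+\sigma^*v(y)\nu^*\big)+q(x)d^*(y)-v(y)+\hat E(x,y).
\end{align*}
Here $\hat E$ has the same expansion as $E$ in \eqref{nf}. Thus $DL_y$ equals the right side of \eqref{subg}. In particular $\p_{\nu^*}L_y\ge0$, and
\[
(\xi\cdot y)^2\le2(\xi\cdot DL_y)^2+o(|\xi|^2d^*(y)).
\]
By \eqref{Rlow} and \eqref{depth},
\begin{align*}
D^2L_y(\xi,\xi)&=2q(\xi)d^*(y)+2R(\xi,y)+o(|\xi|^2|y|^2)\\
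&\ge(4K_0-o(1))|\xi|^2d^*(y)-2C_0(\xi\cdot y)^2\ \ge\ -4C_0(\xi\cdot DL_y)^2 .
\end{align*}
So $G(L_y)$ is convex, where $G(s)=(e^{4C_0s}-1)/(4C_0)$. The function $\hat u=\sup_yG(L_y)$ therefore satisfies $b)$.

For $c)$ take $p=G'(L_y(x))DL_y(x)$, and note that $L_y(x)\ge0$. By convexity,
\[
x\cdot p\ge G(L_y(x))-G(L_y(0))\ge-G(-v(y))\ge v(y)/2 .
\]
Finally, $x\cdot DL_y=L_y(x)+v(y)+q(x)d^*(y)+R(x,y)+o(|x|^2|y|^2)$. The first three terms on the right are nonnegative, and \eqref{subg2} follows.
\end{proof}

Let $\Psi,q^*,\hat\rho^*,\hat v$ be the corresponding objects in the $y$ variable. Define the convex sets
\[
S_h=\{\hat\rho\ge0,\ \hat u\le h\},\qquad S_h^+=\{\hat\rho\ge-Ch,\ \hat u\le h\}.
\]
Here $C$ is fixed so that $\hat\rho\ge-C\hat u$ on $\Phi^{-1}(\overline U)$. Let $r=\max_{S_h}|x|$, and let $\tau$ be the length of the longest chord of $S_h$ parallel to $\nu^*$. Define $S_h^*,S_h^{*+},r^*,\tau^*$ symmetrically. By (L1), $r,r^*\to0$ as $h\to0$. By convexity, $S_{\mu h}\subset\mu S_h$ for $\mu\ge1$.

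Starting at $x\in S_h$ and moving in the direction $-\nu^*$, one remains in $S_h$ until one reaches $\{\hat\rho=0\}$. We call the point $\bar x$ so reached the \emph{foot} of $x$. Since $\p_{\nu^*}\hat\rho\le\beta+Cr$, we have $\hat\rho\le(\beta+Cr)\tau$ on $S_h$. On the other hand, $\hat\rho(x/2)\ge|x|^2/8$ for $x\in S_h$. Also $h=o(\max_{S_h}\hat\rho)$, because $\hat u(s\nu)=o(s)$. Hence
\begin{equation}\label{rtau}
r^2\lesssim(\beta+Cr)\tau,\qquad h=o(\tau),\qquad|x\cdot\nu|\le C\tau\ \text{ on }S_h^+ .
\end{equation}
For the last inequality we used the following observation. A dilation by a factor $1+o(1)$, centred at the maximum point of $\hat\rho$ in $S_h$, takes $S_h$ to a set containing $S_h^+$. This also gives $|S_h^+|=(1+o(1))|S_h|$.

The next lemma is a version of Caffarelli's duality between sections \cite{C96}. Its first part is analogous to an estimate of Liu \cite{Liu} under the strong MTW condition.

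\begin{lemma}\label{polar}
For small $h$ we have
\begin{gather}
(r^*)^2\tau\lesssim h,\qquad r^2\tau^*\lesssim h,\qquad f(0)|S_h|\lesssim g(0)|S_h^*|\lesssim f(0)|S_h|,\label{pol1}\\
|e\cdot e^*|\le Ch\quad\text{for }e\in S_h-S_h,\ e^*\in S_h^*-S_h^*.\label{pol2}
\end{gather}
Consequently $|S_h|\le Ch^{n/2}$.
\end{lemma}

\begin{proof}
Let $e=z_1-z_2$ with $z_1,z_2\in S_h$, and let $A=\frac18(z_1+z_2)+\frac14S_h$. For $x\in A$, the points $2x$ and $x\pm e/8$ belong to $S_h$. So every subgradient $p$ of $\hat u$ at $x$ satisfies
\[
x\cdot p\le h,\qquad|e\cdot p|\le8h .
\]
Let $A^*$ be the set of $w$ such that $(\Phi(x),\Psi(w))\in\Gamma$ for some $x\in A$. By \eqref{subg2}, $A^*\subset S_{3h}^{*+}$. The mass of $\Phi(A)$ is transported into $\Psi(A^*)$, so
\[
f(0)|S_h|\lesssim g(0)|A^*|\le g(0)|S_{3h}^{*+}|\lesssim g(0)|S_h^*| .
\]
By symmetry $g(0)|S_h^*|\lesssim f(0)|S_h|$, and therefore $|A^*|\gtrsim|S_{3h}^{*+}|$.

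If a linear function has oscillation $W$ on a convex body, the slab on which its modulus is at most $s$ contains at most a fraction $2ns/W$ of the volume. Since $0\in S_{3h}^{*+}$, we conclude that \emph{a linear function bounded by $s$ on $A^*$ is bounded by $C(n)s$ on $S_{3h}^{*+}$.}

First take $e=\tau\nu^*$. For $w\in A^*$ and $y=\Psi(w)$, Lemma \ref{convex} $c)$ gives $d^*(y)\lesssim h/\tau$. Now
\begin{equation}\label{yw}
(1+o(1))\,y=w+q^*(w)\nu ,
\end{equation}
and $\beta q^*\ge0$. So $-Ch\le w\cdot\nu^*\le(1+o(1))d^*(y)$ on $A^*$. Hence $|w\cdot\nu^*|\lesssim h/\tau$ on $S_{3h}^{*+}$. Since $w\cdot\nu^*\ge\hat\rho^*(w)+|w|^2/2$, we obtain $(r^*)^2\lesssim h/\tau$. This proves \eqref{pol1}. It also shows that $|w|^2+d^*(\Psi(w))\le Ch/\tau$ on $S_{3h}^{*+}$.

Now let $e$ be arbitrary, $w\in A^*$ and $y=\Psi(w)$. By \eqref{subg} and \eqref{rtau},
\[
|e\cdot y|\le C(h+r^2h/\tau)\le Ch .
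\]
Also $q^*(w)|e\cdot\nu|\le Ch$. Thus $|e\cdot w|\le Ch$ on $A^*$ by \eqref{yw}, and \eqref{pol2} follows.

Finally, the volume product of a symmetric convex body and its polar is at most $C(n)$. So $|S_h||S_h^*|\le Ch^n$.
\end{proof}

\subsection{A monotonicity formula}\label{s42}

Let $(x,y)\in\Gamma$ and $H=u(x)+v(y)$, and suppose that $H\le2h$. Then $\Phi^{-1}(x)\in S_{3h}^+$ and $\Psi^{-1}(y)\in S_{3h}^{*+}$. By \eqref{rtau} and \eqref{pol1},
\begin{equation}\label{prod}
|x|^2|y|^2\lesssim h\,r^2/\tau\lesssim(\beta+Cr)h .
\end{equation}
It follows that $x\cdot y=H-E=O(h)$. Also $(x\cdot\nu)^2|y|^2\le C\tau h=o(h)$, and similarly $|x|^2(y\cdot\nu^*)^2=o(h)$. So \eqref{Rlow} gives
\begin{equation}\label{loss}
R(x,y)\ge-C(n)K_0\frac{r^2}{\tau}\,h-o(h)\ge-(C(n)\eps+o(1))h .
\end{equation}

Define
\[
\psi=x\cdot b_x(x,y),\qquad\psi^*=y\cdot b_y(x,y),\qquad\omega=x\cdot b_{xy}(x,y)\,y .
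\]
We apply \eqref{prod} with $h=H$ and differentiate \eqref{nf}. This shows that the following identities hold on $\Gamma$ up to errors $o(H)$:
\begin{equation}\label{ident}
\psi=\psi^*=H+R,\qquad\omega=\psi+2R,\qquad b_{xx}(x,x)=b_{yy}(y,y)=2R .
\end{equation}
For small $\eps=\eps(n)$, \eqref{loss} then gives $\psi,\psi^*\ge H/2$.

We also need a set on which $\psi$ is bounded above. Let
\[
\mathcal C=\{x:\hat\rho(x)\ge0,\ \hat u(2x)\le h/12\}.
\]
This set is convex, it contains the feet of its points, and $\frac1{24}S_h\subset\mathcal C\subset S_h$. For $x\in\mathcal C$, every subgradient satisfies $x\cdot p\le h/12$. By \eqref{subg2} and \eqref{ident}, $\psi\le h/2$ at all points of $\Gamma$ lying over $\Phi(\mathcal C)$.

Put $\chi(s)=(1-s)_+^2$ and
\[
M(h)=\int\chi(\psi/h)\,d\gamma .
\]
By the preceding bounds, $f(0)|S_h|\lesssim M(h)\lesssim f(0)|S_h|$. In particular
\begin{equation}\label{upper}
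M(h)\le Ch^{n/2}.
\end{equation}

For $\gamma$-almost every $(x,y)$, the functions $u$ and $v$ are twice differentiable at $x$ and $y$. Put
\[
a=(D^2u-b_{xx})(x,x),\qquad a^*=(D^2v-b_{yy})(y,y).
\]
The function $u+v-b\ge0$ has a minimum at $(x,y)$. Testing its Hessian on the vectors $(sx,y/s)$, $s>0$, gives
\begin{equation}\label{CS}
a,a^*\ge0,\qquad aa^*\ge(\omega_+)^2,\qquad a+a^*-2\omega\ge0 .
\end{equation}
Define
\[
Z(h)=\frac1h\int_{(D\times D^*)\cap\{\psi\le h/2\}}(a+a^*-2\omega)\,d\gamma .
\]

\begin{lemma}\label{mono}
If $\eps=\eps(n)$ is small, then $\beta>0$, and there is a sequence $h_k\to0$ along which
\[
\frac{r^2}{\tau}+\frac{(r^*)^2}{\tau^*}+\frac{Z}{M}\longrightarrow0 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: integration along rays.}
Almost everywhere in $D$ we have $\psi=x\cdot Du(x)$. By semiconvexity, $\psi$ has bounded variation on each ray from the origin, and the singular part of its derivative is nonnegative. On almost every ray, the absolutely continuous part is given by
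\begin{equation}\label{radial}
x\cdot D\psi=\psi+a+b_{xx}(x,x).
\end{equation}
We integrate the radial derivative of $|x|^n\chi(\psi/h)$ from the origin to $\p D$, and then over all directions. Since $\chi$ is nonincreasing, the singular part has a favourable sign and may be dropped. The boundary term is $\int_{\p D}(x\cdot\mathbf n)\chi\,d\Hn$, where $\mathbf n$ is the outer normal, and $x\cdot\mathbf n\ge|x|^2/2$. We obtain
\begin{equation}\label{ibp}
n\int_D\chi(\psi/h)\,dx\ge\frac1h\int_D|\chi'(\psi/h)|\big(\psi+a+b_{xx}(x,x)\big)\,dx+\frac1{10}\,I,
\end{equation}
where
\[
I=\int_{\mathcal C\cap\{\hat\rho=0\}}|x|^2\,d\Hn .
\]
The same inequality holds on $D^*$, with $\psi^*$, $a^*$ and a boundary term $I^*$.

We multiply the two inequalities by $f(0)$ and $g(0)$ and add them. Each of the following operations costs at most $o(M)$.
\begin{itemize}
\item Replacing $f(0)$ and $g(0)$ by $f$ and $g$. Indeed $b_{xx}(x,x)=O(h)$, and \eqref{ibp} itself bounds the integral containing $a$.
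\item Restricting the integrals on the right to $D\times D^*$. Indeed $a,a^*\ge0$ and $|S_h^+\setminus S_h|=o(|S_h|)$.
\item Replacing the two weights by $\min\{|\chi'(\psi/h)|,|\chi'(\psi^*/h)|\}$ in front of $a$ and $a^*$. This only decreases the right side. By \eqref{ident}, the minimum is $|\chi'(\psi/h)|+o(1)$.
\end{itemize}
By \eqref{ident}, the sum of the two integrands is
\[
4\psi+8R+(a+a^*-2\omega)+o(h).
\]
Also $hM'(h)=\int|\chi'(\psi/h)|(\psi/h)\,d\gamma$. Using \eqref{loss} and \eqref{CS}, we arrive at
\begin{equation}\label{master}
4hM'(h)\le2nM-\frac1{10}\big(f(0)I+g(0)I^*\big)-\frac Z2+C(n)K_0\frac{r^2}\tau M+o(M).
\end{equation}

\emph{Step 2: the boundary term.}
For a compact set $A\subset\mathcal C$, let $\bar A$ be the set of its feet. Projecting along $\nu^*$ gives
\begin{equation}\label{feet}
|A|\lesssim\tau(\beta+Cr)\,\Hn(\bar A).
\end{equation}

Suppose that $\beta=0$. Choose $x_1\in\mathcal C$ with $|x_1|\gtrsim r$, and let $A=\frac14x_1+\frac12\mathcal C$. On $A$ we have $\hat\rho\gtrsim r^2$. On the other hand, by concavity,
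\[
\hat\rho(x)\le\p_{\nu^*}\hat\rho(\bar x)\,|x-\bar x|\le C|\bar x|\,r .
\]
So $|\bar x|\ge r/C$ on $\bar A$. Since $\tau\le2r$, inequality \eqref{feet} gives $I\ge|S_h|/C$. Moreover $r^2/\tau\le Cr\to0$ by \eqref{rtau}. Then \eqref{master} yields $hM'/M\le n/2-1/C$ for all small $h$. So $h^{-n/2}M(h)\to\infty$ as $h\to0$, contrary to \eqref{upper}. Therefore $\beta>0$.

Now put $x'=x-\beta^{-1}(x\cdot\nu)\nu^*$. This is constant on lines parallel to $\nu^*$. Since $\bar x\cdot\nu=O(|\bar x|^2)$, we have $|\bar x|=(1+o(1))|x'|$. Let $r'=\max_{\mathcal C}|x'|$, attained at $x_1$. Then $r\lesssim r'+\tau$. On $A=\frac34x_1+\frac14\mathcal C$ we have $|x'|\ge r'/2$. So \eqref{feet} gives
\[
I\gtrsim\frac{(r')^2}{\beta\tau}|S_h|\gtrsim\Big(\frac{r^2}{\beta\tau}-o(1)\Big)|S_h| .
\]
The same estimate holds for $I^*$.

\emph{Step 3: conclusion.}
Since $K_0\le2\eps/\beta$, for small $\eps=\eps(n)$ the term containing $K_0$ in \eqref{master} is absorbed by $I$. We get
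\[
\frac{hM'}{M}\le\frac n2-\frac1{C(n)}\Big(\frac{r^2}{\beta\tau}+\frac{(r^*)^2}{\beta\tau^*}+\frac ZM\Big)+o(1).
\]
If the bracket had a positive lower limit as $h\to0$, this would again contradict \eqref{upper}.
\end{proof}

We fix $\eps_n$ so that the above arguments apply.

\subsection{Closeness to a quadratic function}\label{s43}

\begin{lemma}\label{blow}
Let $\delta_0>0$. After a linear change of the variables $x$ and $y$, and multiplication of $(b,u,v)$, $(f,g)$, $\rho$ and $\rho^*$ by positive constants, the following holds in $B_8$:
\begin{gather*}
\|b-x\cdot y\|_{C^3}+\|\rho-x_n\|_{C^2}+\|\rho^*-y_n\|_{C^2}+\sigma+\|f-1\|_{C^\alpha}+\|g-1\|_{C^\alpha}\le\delta_0,\\
\big|u-\tfrac12|x|^2\big|\le\delta_0\ \text{ on }\overline U .
\end{gather*}
Moreover $|x-y|\le\delta_0$ whenever $(x,y)\in\Gamma$ and $x$ or $y$ lies in $B_8$.
\end{lemma}

\begin{proof}
Let $h=h_k$ be given by Lemma \ref{mono}. Choose a matrix $A_k$ with $B_1\subset A_k^{-1}(S_h-S_h)\subset B_n$, and choose $A_k^*$ similarly for $S_h^*$. Write
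\[
x=A_k\xi,\qquad y=A_k^*\eta,\qquad u_k(\xi)=u(x)/h,\qquad v_k(\eta)=v(y)/h .
\]
The rescaled cost is $\xi\cdot N_k\eta+E_k$, where $N_k=A_k^TA_k^*/h$ is bounded by \eqref{pol2}.

\emph{Step 1: compactness.}
For $x\in\overline U$ near $0$ we claim that
\begin{equation}\label{growth}
|\xi|+|x|^2/\tau\le C(1+u_k(\xi)).
\end{equation}
Let $\hat x=\Phi^{-1}(x)$ and $\mu=\max\{1,\hat u(\hat x)/h\}$. By convexity, $\hat x/\mu\in S_h^+$. Hence $|A_k^{-1}\hat x|\le C\mu$, and by \eqref{rtau},
\[
|\hat x|^2/2\le\hat x\cdot\nu-\hat\rho(\hat x)\le C\mu\tau .
\]
Since $|A_k^{-1}\tau\nu^*|\le n$, the definition of $\Phi$ gives \eqref{growth}. The symmetric inequality holds for $y\in\overline V$.

Taking $e=\tau\nu^*$ and $e^*=\tau^*\nu$ in \eqref{pol2} gives $\tau\tau^*\le Ch$. So for bounded $\xi$ and all $y\in\overline V$ near $0$,
\[
|E_k|\le C\frac{r^2\tau^*}h(1+v_k)=o(1)(1+v_k).
\]
Also $E_k\to0$ in $C^3_{\rm loc}$, because $r^2(r^*)^2/h\to0$.

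Next, $\rho(A_k\xi)/\tau-\nu_k\cdot\xi\to0$ in $C^2_{\rm loc}$, where $\nu_k=A_k^T\nu/\tau$. The vectors $\nu_k$ are bounded by \eqref{rtau}. They are bounded away from zero because $\nu_k\cdot A_k^{-1}\tau\nu^*=\beta$. The constant $\sigma$ becomes $\sigma h/\tau\to0$. The same statements hold for $\rho^*$, with $\nu_k^*=(A_k^*)^T\nu^*/\tau^*$.

Let $\xi$ be bounded, and let $\eta$ be a maximiser for $u_k(\xi)$. Then
\[
0\le u_k(\xi)\le\big(C|N_k^T\xi|+o(1)\big)(1+v_k(\eta))-v_k(\eta).
\]
So there is $c_0>0$, independent of the bound on $\xi$, such that for large $k$
\begin{equation}\label{small}
|N_k^T\xi|\le c_0\quad\Longrightarrow\quad u_k(\xi)\le1,\quad v_k(\eta)\le1,\quad|\eta|\le C .
\end{equation}
Suppose that a subsequential limit $N$ of $N_k$ were singular. Then we could find arbitrarily long vectors $\xi$ with $|N^T\xi|<c_0$ and $\xi\cdot\lim\nu_k>0$. For these, \eqref{small} contradicts \eqref{growth}. Thus $N_k^{-1}$ is bounded, and we may replace $A_k^*$ by $hA_k^{-T}$. Then $N_k=I$ and
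\[
\nu_k\cdot\nu_k^*=\frac{\beta h}{\tau\tau^*}\ge\frac1C .
\]
By a further bounded change of variables preserving $\xi\cdot\eta$, we arrange that $\nu_k$ and $\nu_k^*$ are positive multiples of $e_n$. Using \eqref{pol1}, we also arrange that both densities equal $1$ at the origin. They then tend to $1$ in $C^\alpha_{\rm loc}$.

By \eqref{small} and its symmetric version, $u_k$ and $v_k$ are uniformly Lipschitz in a fixed ball. They are semiconvex there with constants tending to $0$. Along a subsequence they converge to convex functions $u_\infty,v_\infty\ge0$. These vanish at $0$ and are nondecreasing in the last variable.

\emph{Step 2: quadratic growth.}
Let $\psi_k=\xi\cdot Du_k$. In a small fixed half ball $B^+$ we have $\psi_k\le1/2$. Since $r^2/\tau\to0$, \eqref{prod} and \eqref{ident} give $\omega/h-\psi_k\to0$ and $b_{xx}(x,x)/h\to0$ there. Since $Z/M\to0$, we have $(a+a^*-2\omega)/h\to0$ in measure. If $a<\omega$, then \eqref{CS} gives
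\[
a+a^*-2\omega\ge(\omega-a)^2/\omega .
\]
Hence $(\psi_k-a/h)_+\to0$ in $L^1(B^+)$. The singular part of $\xi\cdot D\psi_k$ is nonnegative, so we can pass to the limit in \eqref{radial}. We find that $\psi_\infty=\xi\cdot Du_\infty$ satisfies
\[
\xi\cdot D\psi_\infty\ge2\psi_\infty\qquad\text{in the sense of distributions in }B^+ .
\]
So $|\xi|^{-2}\psi_\infty$ is nondecreasing along rays, and $u_\infty\le\psi_\infty\le C|\xi|^2$ in $B^+$. By monotonicity in $\xi_n$, the bound $u_\infty\le C|\xi|^2$ holds in the whole ball. Symmetrically, $v_\infty\le C|\eta|^2$.

\emph{Step 3: reflection.}
By Step 2, a limit $(\xi,\eta)$ of contact pairs satisfies $|\xi|/C\le|\eta|\le C|\xi|$ as soon as one of its components is near $0$. Also, the inequality $u_\infty(\xi)\ge\xi\cdot\eta-v_\infty(\eta)$, with $\eta$ a small multiple of $\xi$, gives $u_\infty\ge|\xi|^2/C$ in $B^+$.

The even reflection $w(\xi)=u_\infty(\xi',|\xi_n|)$ is convex. The limit of the plans, together with its mirror image, is concentrated on the graph of $\p w$. Both its marginals are Lebesgue measure near $0$. Almost every point lies in at most one subdifferential of $w$. Hence $|\p w(A)|=|A|$ for Borel sets $A$ near $0$, that is, $\det D^2w=1$ in the Alexandrov sense.

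Since $w$ is comparable to $|\xi|^2$, fact (B) shows that $w$ is smooth near $0$. By evenness, $e_n$ is an eigenvector of $D^2w(0)$, and we may normalise $D^2w(0)=I$. The lemma follows by first dilating a small fixed ball and then taking $k$ large.
\end{proof}

\subsection{Perturbation estimates}\label{s44}

We follow the iteration scheme of \cite{DF,CF}. We give the details because $U$ is not known beforehand to have a $C^2$ boundary. The comparison step uses an $L^2$ estimate, in the spirit of \cite{GO}.

Consider a problem with $(0,0)\in\Gamma$, $b(\cdot,0)=b(0,\cdot)=0$ and $u(0)=v(0)=0$, so that $u\ge0$. We call it \emph{$(\delta,\theta)$-flat} if the following conditions hold.
\begin{itemize}
\item[(F1)] In $B_4$ we have $|b-x\cdot y|+|b_x-y|+|f-1|+|g-1|\le\delta$.
\item[(F2)] In $B_4$, each of $U$ and $V$ contains $\{x_n>\delta\}$ and is contained in $\{x_n>-\delta\}$. This is the boundary case. In the interior case we require instead that $U$ and $V$ contain $B_4$.
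\item[(F3)] $|u-\frac12|x|^2|\le\theta$ on $\overline U\cap B_4$.
\item[(F4)] Every $(x,y)\in\Gamma$ with $x\in B_2$ or $y\in B_2$ lies in $B_3\times B_3$.
\end{itemize}

\begin{lemma}\label{step}
Let $\alpha_0=1/(2n+4)$. Suppose that the problem is $(\delta,\theta)$-flat, with $\delta+\theta$ smaller than a dimensional constant. Then
\begin{equation}\label{near}
|x-y|\lesssim(\delta+\theta)^{1/2}\qquad\text{on }\Gamma\cap(B_3\times B_3).
\end{equation}
Moreover, there is a symmetric matrix $A$ with $\det A=1$ and $|A-I|\lesssim\theta+\delta^{\alpha_0}$ such that
\[
\big|u(x)-\tfrac12x\cdot Ax\big|\lesssim\theta|x|^3+\delta^{\alpha_0}\qquad\text{on }\overline U\cap B_{1/4}.
\]
In the boundary case, $e_n$ is an eigenvector of $A$.
\end{lemma}

\begin{proof}
We treat the boundary case. The interior case is the same, without reflections. If $(x,y)\in\Gamma\cap(B_3\times B_3)$, then $z=y+3\delta e_n\in U$ and $u(z)\ge u(x)+(z-x)\cdot y-2\delta$. Together with (F3), this gives \eqref{near}.

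Let $W=B_1\cap\{x_n>\delta\}$ and $W^*=(T(W)\cap\{y_n>0\})\cup B_{3/4}^+$. By \eqref{near}, the set $W^*$ differs from $T(W)$ by a set of measure $O(\delta)$. It tends to $B_1^+$ in measure as $\delta+\theta\to0$. Choose $s=1+O(\delta)$ with $|B_s^+|=|W^*|$.

Let $w$ be the Brenier potential from $B_s$ to the union of $W^*$ and its mirror image, and let $w^*$ be the dual potential. We take them uniformly Lipschitz, with $w(x)+w^*(y)\ge x\cdot y$ on $B_4\times B_4$. By uniqueness they are even in the last variable, and $Dw$ transports $B_s^+$ onto $W^*$.

By (A), $\det D^2w^*=1$ in $B_{3/4}$. By compactness, $w^*$ is uniformly close there to $\frac12|y|^2$, up to a constant. So (B) shows that $w^*$ and $w$ are smooth and uniformly convex in $B_{3/5}$, with dimensional bounds.

Let $\gamma'$ be the restriction of $\gamma$ to $W\times\R^n$. Its marginals differ from Lebesgue measure on $B_s^+$ and $W^*$ by $O(\delta)$ in total variation. On $\overline U\times\overline V$ we have $x\cdot y\le u+v+\delta$. Therefore
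\begin{align*}
\int(w(x)+w^*(y))\,d\gamma'&\le\int_{B_s^+}x\cdot Dw\,dx+C(n)\delta\\
&\le\int(u(x)+v(y))\,d\gamma'+C(n)\delta\ \le\ \int x\cdot y\,d\gamma'+C(n)\delta .
\end{align*}
The function $w(x)+w^*(y)-x\cdot y$ is nonnegative. For contact pairs with $x\in B_{1/2}$, it is $\gtrsim|y-Dw(x)|^2$ by \eqref{near}. Since $Du=T+O(\delta)$, we obtain
\[
\int_{W\cap B_{1/2}}|Du-Dw|^2\lesssim\delta .
\]
Both functions are Lipschitz. By the Poincar\'e inequality, after adding a constant to $w$,
\[
|u-w|\lesssim\delta^{1/(n+2)}=\delta^{2\alpha_0}\qquad\text{on }\overline U\cap B_{1/2}.
\]

The difference $w-\frac12|x|^2$ solves a linear uniformly elliptic equation with smooth coefficients. By (F3) and evenness,
\[
\big\|w-\tfrac12|x|^2\big\|_{C^3(B_{1/4})}\lesssim\theta+\delta^{2\alpha_0}.
\]
Finally, $u\ge0=u(0)$ gives $|w(0)|\lesssim\delta^{2\alpha_0}$ and $|Dw(0)|\lesssim\delta^{\alpha_0}$. We take $A=D^2w(0)$.
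\end{proof}

\begin{proof}[Proof of Proposition \ref{local}]
We have already shown that $\beta>0$. Rescale as in Lemma \ref{blow}, with $\delta_0$ small.

Let $(x_1,y_1)\in\Gamma$ with $x_1\in\p U\cap B_1$. Then $y_1\in\p V$ by (L4). Translate $(x_1,y_1)$ to the origin, and subtract functions of one variable from $b,u,v$ as in \S\ref{normal}. The set $U$ keeps the form $\{\rho+\sigma u>0\}$, with a new $\rho$ that is still $C^2$-close to $x_n$. By a linear change close to the identity, we arrange that $b_{xy}(0,0)=I$, that $f(0)=g(0)=1$, and that $D\rho(0)$ and $D\rho^*(0)$ are parallel to $e_n$. The resulting problem is $(C\delta_0,C\delta_0)$-flat.

Fix a small dimensional constant $t$. We apply Lemma \ref{step} repeatedly. After each application we substitute $x\to tA^{-1/2}x$ and $y\to tA^{1/2}y$, and divide $b,u,v$ by $t^2$. Condition (F4) is preserved, by \eqref{near}. As long as the product of the matrices $A^{-1/2}$ stays close to $I$, the $k$-th problem is $(\delta_k,\theta_k)$-flat with
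\[
\delta_k\le C\delta_0t^{k\alpha},\qquad\theta_{k+1}\le t^{1/2}\theta_k+C\delta_k^{\alpha_0}.
\]
For (F2) we used that $\sigma$ is multiplied by a factor of order $t^k$, and that $0\le u\le9$ on $\overline U\cap B_4$.

Thus $\theta_k\le C\delta_0^{\alpha_0}t^{k\alpha_1}$, where $\alpha_1=\alpha\alpha_0$. For small $\delta_0$, the products of the matrices therefore stay close to $I$ and converge geometrically. So $u$ is pointwise $C^{2,\alpha_1}$ at $x_1$, with a uniform constant and with Hessian close to $I$.

Now let $x\in U$ be near $0$, let $\varrho=\dist(x,\p U)$, and let $x_1\in\p U$ be a nearest point. Consider the problem at $x_1$ at the scale $t^k\approx\varrho$, and recentre it at a contact pair over $x$. By \eqref{near}, on a ball of radius comparable to $\varrho$ we obtain a $(C\varrho^{\alpha},C\varrho^{\alpha_1/2})$-flat problem of the interior type. The same iteration shows that $u$ is pointwise $C^{2,\alpha_1/2}$ at $x$, with a uniform constant. It also gives $|D^2u(x)-D^2u(x_1)|\le C\varrho^{\alpha_1/2}$. The proposition follows with $\alpha'=\alpha_1/2$.
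\end{proof}

\subsection{Proof of Theorem \ref{thm1} $ii)$, $iii)$ and Corollary \ref{cor1}}\label{s45}

We return to the original variables. By Proposition \ref{local}, $T$ is a $C^{1,\alpha'}$ diffeomorphism from a neighbourhood of $x_0$ in $\overline U$ onto a neighbourhood of $y_0$ in $\bOs$. Hence $v\in C^{2,\alpha'}(\bOs)$ near $y_0$. Define $x=x(y,Dv)$ by $b_y(x,y)=Dv$. Then
\begin{equation}\label{bvp}
\det\big(D^2v-b_{yy}(x,y)\big)=|\det b_{xy}(x,y)|\,\frac{g(y)}{f(x)}\ \text{ in }\Os,\qquad b(x,y)-v=0\ \text{ on }\p\Os .
\end{equation}
The equation is now uniformly elliptic, and its right side is a $C^\alpha$ function of $y$. The derivative of the boundary condition with respect to $Dv$ is $b_{xy}^{-1}b_x$. It is oblique, because $\beta>0$.

The rest is linear Schauder theory \cite[Chapter 6]{GT}. Subtract from $v$ its Taylor polynomial at a point. The remainder solves a constant coefficient oblique problem, with errors of order $\min\{\alpha,2\alpha'\}$ in the equation and of order $2$ in the boundary condition. So $\alpha'$ improves to $\min\{\alpha,2\alpha'\}$, and after finitely many steps $v\in C^{2,\alpha}$.

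Then $T\in C^{1,\alpha}$ and $u\in C^{2,\alpha}$ up to $\F$. Since $u=0$ and $Du\ne0$ on $\F$, the free boundary is $C^{2,\alpha}$. For smooth data, taking tangential difference quotients in \eqref{bvp} and bootstrapping gives $v\in C^\infty$, and hence $\F\in C^\infty$. \qed

\begin{proof}[Proof of Corollary \ref{cor1}]
By scaling we may assume that $\dist(\Om,\Os)=1$, so that $R$ is small. Let $X\supset\Om$ be a ball of radius $R$. On $\bX\times\bOs$, the derivatives of $c$ up to order four and the matrix $b_{xy}^{-1}$ are bounded by a constant $C=C(n,p)$. The maps $P_x$ and $Q_y$ are injective. So for small $R$, conditions (H1)--(H3) hold with $\kappa\ge1/C$, $\kappa^*\ge1/R-C$ and $K\le C$. Hence $K\le\eps_n\kappa\kappa^*$ when $R$ is small enough.
\end{proof}

\section{Application to the complete transport problem}\label{S5}

\begin{proof}[Proof of Theorem \ref{thm2}]
Let $u$ and $v$ be Kantorovich potentials that are $c$-transforms of each other, and take $U=\Om$, $V=\Os$. Fix $x_0\in\p\Om$ with inner normal $n_0$, and normalise $u(x_0)=0$. Let $\nu(x_0,y)$ now be the unit vector in the direction of $b_{xy}^{-1}n_0$. This is the inner normal of $Q_y(\Om)$ at $Q_y(x_0)$.

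By Blaschke's rolling theorem, the inequality in \eqref{sub} holds for \emph{all} $x\in\overline\Om$. So the following version of Lemma \ref{slide} $a)$ holds. If $P(y')=P(y)+\mu n_0$ with $\mu>0$, then
\[
\phi_{y'}\ge\phi_y+C^{-1}\mu|x-x_0|^2\qquad\text{on }\overline\Om .
\]

We repeat \S\ref{S3}, with lines parallel to $n_0$ in place of rays from the origin. The steps concerning the signs of $u$ and $v$ are no longer needed.
\begin{itemize}
\item The proof of Lemma \ref{bdry} shows that, for $(x_0,y_0)\in\Gamma$, the half line $P(y_0)-\R_+n_0$ does not meet $P(\Os)$. So $y_0\in\p\Os$ and $\beta\ge0$.
\item In Lemma \ref{uniq} we take the curve $p(t)=(1-t)p_0+tp_1-\mu(t)n_0$, with $\mu(t)$ maximal subject to $p(t)\in P(\overline{\Om'})$. Then $\ddot p$ is parallel to $n_0$, so \eqref{crit} holds. It gives $\phi_{y_t}\le\max\{\phi_{y_0},\phi_{y_1}\}$. Hence $y_0$ is unique.
\item The proof of the second assertion of Lemma \ref{inv} is unchanged.
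\end{itemize}

Thus (L1)--(L4) hold at $(x_0,y_0)$, with $\sigma=0$ and with $\rho$ a defining function of $\Om$. Proposition \ref{local} applies. So does the argument of \S\ref{s45}, with the oblique boundary condition $\rho(x(y,Dv))=0$.

Hence $T$ is a $C^{1,\alpha}$ diffeomorphism near every point of $\p\Om$, smooth if the data are smooth, and it is injective on $\p\Om$. The set $T(\p\Om)$ is open and closed in the connected set $\p\Os$, so it equals $\p\Os$. The theorem follows by compactness.
\end{proof}

\section{Necessity of a curvature bound}\label{S6}

\begin{proof}[Proof of Theorem \ref{thm3}]
We adapt Loeper's construction \cite{Lo} to the boundary. For small $|t|$, let $P(y_t)$ be the first point at which the ray through $P(y_0)+tb_{xy}\eta$ meets $P(\bOs)$. Then $y_t\in\p\Os$ and $\dot y_0=\eta$.

The hypersurfaces $\{\phi_{y_0}=0\}$ and $\{\p_t\phi_{y_t}|_{t=0}=0\}$ meet transversally at $x_0$, and $\xi$ is tangent to both. Take $x=x_0+s\xi+o(s)$ in their intersection. Formula \eqref{crit} gives
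\[
\p_t^2\phi_{y_t}(x)\big|_{t=0}=\frac{s^2}{2\beta}\big(\beta\,\fS(\xi,\eta)+\II(\xi,\xi)\,\II^*(\eta,\eta)\big)+o(s^2)<0 .
\]
Fix a small $s$, and then a small $\delta$. With $y_\pm=y_{\pm\delta}$, we have $\phi_{y_\pm}(x)<0=\phi_{y_0}(x)$. After moving $x$ slightly, we conclude that
\begin{equation}\label{nosupp}
\phi_{y_0}\le u_*:=\max\{0,\phi_{y_+},\phi_{y_-}\}\quad\text{does not hold on }X .
\end{equation}

Let $f\equiv1$, $m_\pm=|\{u_*=\phi_{y_\pm}>0\}|$ and $m=m_++m_-<|X|$. By duality, the only optimal partial plan from $f$ to $m_+\delta_{y_+}+m_-\delta_{y_-}$ with mass $m$ sends these two sets to $y_\pm$. Choose smooth positive densities $g_k$ on $\bOs$, of mass $m$, converging weakly to this measure.

The corresponding potentials $u_k$ are uniformly Lipschitz and vanish on the inactive sets. By stability of optimal plans, any limit of them has the same gradient as $u_*$ almost everywhere and vanishes on $\{u_*=0\}$. So $u_k\to u_*$ uniformly. Near $x_0$, the free boundaries $\F_k$ are uniformly Lipschitz graphs. They converge to $\F_*=\{\max\{\phi_{y_+},\phi_{y_-}\}=0\}$.

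Suppose that every $\F_k$ is $C^1$. If $x\in\F_k$ and $y$ is in contact with $x$, then $b_x(x,y)$ is an inner normal of $\F_k$. By Lemma \ref{bdry}, which does not use $K$, the point $y$ is therefore unique, lies on $\p\Os$, and has $\beta\ge0$. In particular it depends continuously on $x\in\F_k$.

Any limit $(x,y)$ of such pairs satisfies $x\in\F_*$, $y\in\p\Os$, $\beta(x,y)\ge0$ and $u_*\ge b(\cdot,y)-b(x,y)$. In particular $b_x(x,y)\in\p u_*(x)$. If $x$ is near $x_0$ and only one of the functions $\phi_{y_\pm}$ vanishes at $x$, this forces $y$ to be the corresponding point $y_\pm$. If $x=x_0$, it forces $y\in\{y_t:|t|\le\delta\}$.

Now take connected pieces of $\F_k$ in $B_\varrho(x_0)$ whose limit meets both faces of $\F_*$, and consider their images in $\p\Os$. Let $k\to\infty$ and then $\varrho\to0$. We obtain a connected subset of the arc $\{y_t:|t|\le\delta\}$ that contains $y_+$ and $y_-$, and all of whose points satisfy $\phi_y\le u_*$. It must contain $y_0$, which contradicts \eqref{nosupp}.
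\end{proof}

\begin{remark}
The hypotheses of Theorem \ref{thm3} can be met in every dimension $n\ge3$. Take
\[
c=\tfrac12|x-y|^2+\tfrac13x_1^2y_2^2,\qquad\Os=B_1(2e_n),
\]
and let $X$ be a small ball centred at $0$. At $x=0$ we have $P_0(y)=y$ and $b_{xy}=I$. The Hessian of $b(\cdot,y)$ in the coordinates $Q_y$ is $-I+\frac23y_2^2\,e_1\otimes e_1<0$ there. So (H1)--(H3) hold if $X$ is small enough. At $x_0=0$ and $y_0=e_n$, with $\xi=e_1$ and $\eta=e_2$, we have $\beta=\II=\II^*=1$ and $\fS=-4/3$. Thus \eqref{neg} holds.
\end{remark}

\end{document}
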